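# The remainder in Weyl's law on sub-Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Weyl's law with a power-saving remainder on every closed equiregular sub-Riemannian manifold. Let $Q$ be the Hausdorff dimension. We obtain the Avakumović–Levitan–Hörmander remainder $O(\lambda^{Q-1})$ for every metric on a locally flat distribution, which covers all equiregular structures of dimension at most four. We show that this remainder fails in dimension five. For arbitrary structures of step two we find the optimal statement: the remainder is $O(\lambda^{Q-1+\varepsilon})$ for every $\varepsilon>0$, and no fixed subpolynomial factor can replace $\lambda^\varepsilon$.

## 1. Introduction

Let $M$ be a closed $n$-manifold with a smooth positive density $\mu$, and let $D\subset TM$ be a smooth subbundle of rank $m$ with a metric. We assume that $D$ is *equiregular of step $r$*: the distributions $D^1=D$, $D^{j+1}=D^j+[D,D^j]$ have constant rank, and $r$ is the first index with $D^r=TM$. Put $Q=\sum_j j\operatorname{rank}(D^j/D^{j-1})$.

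In a local orthonormal frame of $D$, the sub-Laplacian is $L=\sum X_i^*X_i$. For an orthonormal eigenbasis $L\varphi_j=\lambda_j^2\varphi_j$, set
$$N(\lambda)=\#\{j:\lambda_j\le\lambda\},\qquad e(\lambda,q)=\sum_{\lambda_j\le\lambda}|\varphi_j(q)|^2 .$$

### Previous results

Métivier [Mé] proved in 1976 that
$$e(\lambda,q)\sim c(q)\lambda^Q,\qquad N(\lambda)\sim c_M\lambda^Q,\qquad c_M=\int_M c\,d\mu .$$
Here $c(q)=\widehat e^{\,q}(1,0,0)/\Gamma(1+Q/2)$, and $\widehat e^{\,q}$ is the heat kernel of the nilpotentization at $q$.

Ben Arous [BA] and Colin de Verdière, Hillairet and Trélat [CHT1] obtained complete heat kernel expansions. The latter authors used them to derive microlocal and singular Weyl laws [CHT2]. Real-time heat expansions, however, give only a logarithmic saving for $N(\lambda)$.

In the Riemannian case the remainder is $O(\lambda^{n-1})$, by Avakumović, Levitan and Hörmander [Hö]. The analogous bound $O(\lambda^{Q-1})$ for $N(\lambda)$ is due to Melrose [Me1] for three-dimensional contact structures and to Savale [Sa] for four-dimensional quasi-contact structures. Both proofs use wave parametrices specific to those geometries. To my knowledge, no power saving was known for general equiregular structures, even in step two, and no counterexample to $O(\lambda^{Q-1})$ was known.

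### New results

Call $D$ *flat* if it is locally diffeomorphic to the horizontal distribution of a Carnot group. This puts no condition on the metric or on $\mu$.

**Theorem 1.** *Uniformly in $q\in M$,*
$$e(\lambda,q)=c(q)\lambda^Q+O(\lambda^{Q-1/r}).$$
*If $D$ is flat, the remainder is $O(\lambda^{Q-1})$. The same bounds hold for $N(\lambda)-c_M\lambda^Q$.*

By the normal forms of Darboux and Engel, the flat case includes contact and quasi-contact structures in all dimensions, and Engel structures. Hence it includes every equiregular structure of dimension at most four.

**Theorem 2.** *If $r=2$, then for every $\varepsilon>0$,*
$$N(\lambda)=c_M\lambda^Q+O(\lambda^{Q-1+\varepsilon}).$$

There is no assumption on the corank of $D$ or on the ranks of its Levi forms.

**Theorem 3.** *Let $\Psi\ge1$ be nondecreasing, with $\Psi(\lambda)=O(\lambda^\varepsilon)$ for every $\varepsilon>0$. There is a smooth structure of rank four and step two on a closed five-manifold, so that $Q=6$, for which*
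$$\limsup_{\lambda\to\infty}\frac{N(\lambda)-N(\lambda-1)}{\lambda^{Q-1}\Psi(\lambda)}=\infty .$$
*In particular, $N(\lambda)-c_M\lambda^Q$ is not $O(\lambda^{Q-1}\Psi(\lambda))$.*

Thus Theorem 2 is optimal, and five is the least dimension in which the remainder $O(\lambda^{Q-1})$ fails. I do not claim that the exponent $1/r$ in Theorem 1 is optimal.

The upper bounds use no parametrix. We compare $L$, for as long a wave time as possible, with a model operator that has a positive commutator with a generator of dilations. The counterexample contains many very short orbits that close up to very high order.

We use the standard semiclassical calculus [Zw]. We write $\operatorname{Op}$ for Weyl quantization and $\{f,g\}=H_fg$, so that $\{\xi,x\}=1$.

## 2. Two abstract lemmas

The first lemma is a form of Mourre theory [JMP, HSS]. We include a proof because we need uniform constants.

**Lemma 4.** *Let $A$ be self-adjoint and let $H$ be bounded and self-adjoint, with $\|\operatorname{ad}_A^jH\|\le C_j$ for all $j\ge0$. Suppose that*
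$$1_I(H)\,i[H,A]\,1_I(H)\ge\theta\,1_I(H)$$
*for an open interval $I$ and some $\theta>0$. Suppose that $\|A^jv\|\le C_j\Lambda^j$ for all $j\ge0$, where $\Lambda\ge1$.*

*Then on each compact subset of $I$, the spectral measure of $H$ at $v$ has a smooth density whose $j$-th derivative is $O(\Lambda^{j+1})$. The constants depend only on $(C_j)$, $\theta$, $I$ and the compact set.*

*Proof.* Let $\chi\in C_c^\infty(I)$ and $u(t)=e^{-itH}\chi(H)v$. By the Fourier and Duhamel formulas, smooth functions of $H$ have bounded iterated commutators with $A$. Hence $\|A^ju(0)\|\lesssim\Lambda^j$. By Fourier inversion, it suffices to show that $\langle u(T),u(0)\rangle=O((\Lambda/T)^N)$ for $T\ge2$ and every $N$.

Choose a real $g\in C_c^\infty(-\theta/2,-\theta/4)$ with $\int g^2=1$. Put
$$\ell=N\log T,\quad f(a)=\exp\Big(-\ell\int_{-\infty}^a g^2\Big),\quad F=f\Big(\frac{A-\theta t}{T}\Big),\quad G=g\Big(\frac{A-\theta t}{T}\Big).$$
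If $B$ has bounded iterated commutators with $A$, Taylor expansion of $e^{i\sigma A}Be^{-i\sigma A}$ gives
$$FB=\sum_{j<J}\frac{\operatorname{ad}_A^jB}{j!\,T^j}\,f^{(j)}\Big(\frac{A-\theta t}{T}\Big)+O(\ell^{J+1}T^{-J}).$$
Take $J=N+3$. Since $f\ge T^{-N}$ and $|f^{(j)}|\lesssim\ell^jf$, we get
$$FBF^{-1}=B-\tfrac{\ell}{T}[A,B]G^2+O(\ell^2T^{-2}).\tag{1}$$

Let $w=Fu$, and choose $\tilde\chi\in C_c^\infty(I)$ with $\tilde\chi\chi=\chi$. Formula (1) for $\tilde\chi(H)$, together with $[G,\tilde\chi(H)]=O(1/T)$, gives
$$\|(1-\tilde\chi(H))Gw\|\lesssim \ell T^{-1}\|w\|.$$
Formula (1) for $H$ then gives
$$\tfrac12\tfrac{d}{dt}\|w\|^2=\tfrac{\ell}{T}\langle(\theta-i[H,A])Gw,Gw\rangle+O(\ell^2T^{-2})\|w\|^2\le C\ell^2T^{-2}\|w\|^2 .$$
Therefore
$$\|1_{A\le\theta T/2}\,u(T)\|\le\|w(T)\|\lesssim\|w(0)\|\lesssim(\Lambda/T)^N.$$
Since also $\|1_{A>\theta T/2}\,u(0)\|\lesssim(\Lambda/T)^N$, the claim follows. ∎

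Fix an even Schwartz function $\phi_0$ whose Fourier transform is supported in $(-1,1)$ and equals $1$ near $0$. Put
$$F_S=1_{[-1,1]}*S\phi_0(S\,\cdot),\qquad F_\infty=1_{[-1,1]}.$$

**Lemma 5.** *Let $\nu,\tilde\nu$ be positive measures on $[0,\infty)$ with $(\nu+\tilde\nu)[0,s]\le C(1+s)^C$. Suppose that $\tilde\nu$ has a density on $[1/2,2]$ whose $j$-th derivative is $O(\Lambda^{j+1})$ for all $j$. Suppose that the cosine transforms of $\nu$ and $\tilde\nu$ differ by at most $\delta$ on $(-T,T)$, where $T,\Lambda\ge1$. Then for every $N$,*
$$\nu(F_S)-\tilde\nu[0,1]=\begin{cases}O((\Lambda/S)^N+\delta T),&1\le S\le T,\\ O(\Lambda/T+\delta T),&T\le S\le\infty.\end{cases}$$

*Proof.* For $S\le T$ we have $\nu(F_S)=\tilde\nu(F_S)+O(\delta T)$. Taylor expand the density of $\tilde\nu$ at $1$. All moments of $\phi_0$ of positive order vanish, which gives the first line.

Next choose an even Schwartz function $\psi\ge1_{[-1,1]}$ with Fourier support in $(-1,1)$. Testing against $\psi(T(s-s_0))+\psi(T(s+s_0))$ shows that
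$$\nu\{|s-s_0|\le1/T\}\lesssim\Lambda/T+\delta\qquad(3/4\le s_0\le5/4).$$
For $S\ge T$ and $s\ge 0$ we have $|F_S(s)-F_T(s)|\lesssim(1+T|s-1|)^{-N}$. Summing over intervals of length $1/T$ gives the second line. ∎

## 3. Proof of Theorem 1

Put $\bar r=1$ if $D$ is flat, and $\bar r=r$ otherwise. All choices below can be made locally smoothly in $q$, so all constants are uniform in $q$.

### The model

Take privileged coordinates $y$ at $q$, with weights $w_j\le r$ and dilations $\delta_t$ (see [CHT1, §2]). The nilpotent approximations $\widehat X_i$ are left-invariant fields for a Carnot group law on $\mathbb R^n$. Let $Y_1,\dots,Y_n$ be a homogeneous left-invariant frame. Then
$$X_i=\widehat X_i+\sum_ja_{ij}Y_j,$$
where $a_{ij}$ vanishes at $0$ to weighted order at least $w_j$. In the flat case we use the coordinates of the given Carnot group, translated to $q$. Then $a_{ij}=0$ whenever $w_j>1$.

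Normalize $dy$ to agree with $\mu$ at $0$. Passing unitarily to $L^2(dy)$ replaces $X_i$ by $X_i+b_i$, with $b_i$ smooth.

We truncate as in [CHT1]. Choose $\chi\in C_c^\infty$, invariant under $\delta_{-1}$ and equal to $1$ on the unit ball. For $R\ge1$ and $|h|R^{\bar r}\le c_1$, with $c_1$ small, define
$$X_i^{h,R}=\widehat X_i+\chi(\delta_{1/R}y)\Big(\sum_jh^{1-w_j}a_{ij}(\delta_hy)Y_j+hb_i(\delta_hy)\Big),\qquad L_{h,R}=\sum_i(X_i^{h,R})^*X_i^{h,R}.$$
On $\delta_R\{|y|<1\}$, this is $h^2L$ in dilated coordinates.

The added coefficient of $Y_j$ equals $hR^{w_j}\tilde a_{ij}(hR,\delta_{1/R}y)$, where $\tilde a_{ij}(t,y)=\chi(y)t^{-w_j}a_{ij}(\delta_ty)$ is smooth. This coefficient is $O(c_1)$, and so are all its derivatives along the $Y_l$ and along $Z=\sum w_ly_l\partial_{y_l}$.

Call an operator *tame* if it is a polynomial in the $Y_j$ whose coefficients have uniformly bounded $Y$-derivatives of all orders. Let $A=-i(Z+Q/2)$. Since $[\widehat X_i,Z]=\widehat X_i$, the following operators are tame:
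$$\operatorname{ad}_A^jL_{h,R},\qquad c_1^{-1}\big(i[L_{h,R},A]-2L_{h,R}\big),\qquad R^{-jr}\partial_h^jL_{h,R}.\tag{2}$$

### The commutator estimate

All powers of $L_{h,R}$ are essentially self-adjoint on $C_c^\infty$, by completeness [Ch]. Let $\mathcal H^l$, $l\in\mathbb Z$, be the Sobolev scale of $L_{h,R}$.

On every left translate of the unit ball, our fields are bounded in $C^\infty$ and satisfy Hörmander's condition uniformly. For such families the local subelliptic estimates have uniform constants [CHT1, Appendix B]. Summing over a cover of bounded overlap gives $\|Y^\alpha u\|\lesssim\|u\|_{\mathcal H^l}$ for some $l=l(\alpha)$. Conversely, $L_{h,R}$ is tame. So tame operators act on $\bigcap_l\mathcal H^l$, and by duality on $\bigcup_l\mathcal H^l$, with uniform bounds.

Let $z=1+it$. By Duhamel's formula, derivatives and commutators of $e^{-zL_{h,R}}$ are sums of integrals of products
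$$z^je^{-s_0zL_{h,R}}B_1e^{-s_1zL_{h,R}}\cdots B_je^{-s_jzL_{h,R}},\qquad \sum s_l=1,$$
where the $B_l$ are controlled by (2). Every exponential is a contraction on each $\mathcal H^l$. One of them has $s_l\ge1/(j+1)$, and it maps any space of the scale boundedly to any other. Hence, between any two spaces of the scale,
$$\operatorname{ad}_A^je^{-L_{h,R}}=O(1),\qquad \partial_h^2e^{-(1+it)L_{h,R}}=O((1+t^2)R^{2r}).\tag{3}$$
In the same way,
$$i[-e^{-L_{h,R}},A]=2L_{h,R}e^{-L_{h,R}}+O(c_1).$$
For $c_1$ small, Lemma 4 therefore applies to $H=-e^{-L_{h,R}}$ on the interval corresponding to $1/5<L_{h,R}<5$.

The Dirac mass at $0$ is bounded in some $\mathcal H^{-l}$, and it is an eigendistribution of $A$. By (3), its image $v$ under $e^{-L_{h,R}}$ satisfies $\|A^jv\|\lesssim1$. Thus the measure
$$\tilde\nu(F)=F(\sqrt{L_{h,R}})(0,0)$$
satisfies the hypotheses of Lemma 5 with $\Lambda=1$.

### Comparison with $L$

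Take $h=1/\lambda$ and $R=(c_1\lambda)^{1/\bar r}$. Define $\nu_q[0,s]=\lambda^{-Q}e(s\lambda,q)$, which is $O((1+s)^Q)$ by [Mé].

Waves propagate with speed at most one for the sub-Riemannian distance [Me2]. A horizontal curve from $0$ needs length at least $c_2R$ to leave $\delta_R\{|y|<1\}$. So $\nu_q$ and $\tilde\nu$ have the same cosine transform for $|t|<T=c_2R$. By Lemma 5,
$$\nu_q[0,1]=\tilde\nu[0,1]+O(\lambda^{-1/\bar r}),\qquad \nu_q(F_S)=\tilde\nu[0,1]+O(S^{-\infty})\quad(S\le T).\tag{4}$$

It remains to compute $\tilde\nu[0,1]$. Put $S_0=\lambda^{1/(2r+4)}$ and $R_0=S_0/c_2$. Up to errors $O(\lambda^{-\infty})$, we may replace $F_{S_0}(\sqrt E)$ by a function $f(E)$ with fixed compact support and $\|f\|_{C^4}\lesssim S_0^4$. Write
$$f(E)=\int k(t)e^{-(1+it)E}dt,\qquad |k(t)|\lesssim S_0^4(1+|t|)^{-4}.$$
For $|h'|\le h$, let $\Theta(h')=f(L_{h',R_0})(0,0)$. By (3), $\Theta''=O(S_0^4R_0^{2r})=O(\lambda)$. Conjugation by $\delta_{-1}$ shows that $\Theta$ is even. Therefore $\Theta(h)-\Theta(0)=O(1/\lambda)$.

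Finite propagation speed gives $\Theta(h)=\nu_q(F_{S_0})+O(\lambda^{-\infty})$. The spectral function of the nilpotent operator is exactly $c(q)s^Q$, so $\Theta(0)=c(q)+O(\lambda^{-\infty})$. By (4), $\tilde\nu[0,1]=c(q)+O(1/\lambda)$, and Theorem 1 follows. ∎

When $r=2$, integrating the second formula of (4) also gives, for a small constant $c_3>0$,
$$\operatorname{Tr}F_S(\sqrt L/\lambda)=c_M\lambda^Q+O(\lambda^{Q-1}),\qquad S=c_3\lambda^{1/2}.\tag{5}$$

## 4. A microlocal dilation in step two

In general no vector field both dilates $M$ and preserves $D$. We construct a Hamiltonian substitute. The essential point is that its bounds do not depend on how small the nonzero eigenvalues of the Levi form are.

Let $k=n-m$. Use coordinates $(x,y)\in\mathbb R^m\times\mathbb R^k$ with duals $(\xi,\eta)$, and write
$$y=(y',z),\qquad\eta=(\eta',\tau),\qquad u=(x,y',\eta').$$
Let $o$ be the point where $\tau=1$ and all other coordinates vanish. Consider real symbols
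$$p_i=\xi_i+f_i(x,y)\cdot\eta,\qquad f_i(0)=0,\qquad 1\le i\le m.$$
The skew matrix $B=(\{p_i,p_j\})$ is independent of $\xi$ and linear in $\eta$. Write $B^j$ for its $j$-th exterior power as a two-form.

Put
$$\kappa_s(u,\xi,z,\tau)=(su,s\xi,s^2z,\tau),\qquad p^s=s^{-1}p\circ\kappa_s,\qquad a_0=x\cdot\xi+y'\cdot\eta'+2z\tau.$$
The family $p^s$ is smooth at $s=0$. Its limit $p^0$ is a polynomial of degree at most two, and $\{p^0,a_0\}=p^0$.

**Proposition 6.** *Suppose that on the complex ball of radius $1/C_0$ about $o$, the $f_i$ are holomorphic and bounded by $C_0$, and*
$$|B^j|\le C_0|B^j(o)|\quad\text{for all }j.\tag{6}$$
*Then there are a neighborhood $U$ of $o$ and, for small $s>0$, real functions $\tilde p=(\tilde p_i)$, $a$ and a matrix function $\mathsf r$ on $\mathbb R^{2n}$ such that:*

1. *$\tilde p=p^s$ on $U$, and $\{\tilde p,a\}=(1+\mathsf r)\tilde p$ everywhere.*
2. *$\tilde p-p^0$, $a-a_0$ and $\mathsf r$ are $O(s)$ in $C^\infty$ and are supported in a fixed compact set.*
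3. *On $U$, the function $a$ is a combination of $z$, $u_iu_j$ and $\xi_iu_j$, with coefficients bounded in $C^\infty$.*

*The set $U$, the range of $s$ and all bounds depend only on $n$ and $C_0$.*

*Proof.* Here "bounded" means holomorphic and uniformly bounded on a complex ball of uniform radius. We shrink this ball finitely many times.

**Step 1: uniform Darboux coordinates.** Let $\Sigma=\{p=0\}$, with coordinates $(x,y,\eta)$. Let $\vartheta$ be the restriction to $\Sigma$ of the canonical one-form, and let $\omega=d\vartheta$. Let $\mathcal E$ be the Euler field of the cotangent fibers.

Take the frame of $\Sigma$ consisting of $\partial_y$, $\partial_\eta$ and the fields $H_{p_i}$ with their $\xi$-components omitted. In this frame, $\omega$ is the direct sum of $d\eta\wedge dy$ and $-B$. So (6) implies
$$|\omega^l|\lesssim|\omega^l(o)|\quad\text{for all }l.\tag{7}$$

The coordinates $\tau$, $z$ and $w=(\sqrt\tau\,x,\sqrt\tau\,y',\eta'/\sqrt\tau)$ are homogeneous for $\mathcal E$, of degrees $1$, $0$ and $1/2$. Add to $\tau$ a suitable linear form in $\sqrt\tau\,w$, and change $w$ orthogonally. We can then arrange that, at $o$,
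$$\omega=d\tau\wedge dz+\sum_{j=1}^db_j\,dw_{2j-1}\wedge dw_{2j},\qquad0<b_1\le\dots\le b_d\lesssim1.\tag{8}$$
We claim that (8) holds identically after a bounded change of coordinates that preserves the degrees and the differentials at $o$.

By (7), $\omega^{d+2}=0$, and $\omega^{d+1}/|\omega^{d+1}(o)|$ is a bounded decomposable form. By Cauchy's estimates it stays close to its value at $o$. Thus $\ker\omega$ is an integrable distribution with a bounded frame, transverse to the conic slice $\{w_l=0:l>2d\}$. We extend functions from this slice as constants along the leaves. This reduces the claim to the slice, where $\omega$ is symplectic.

Let $\Pi$ be the Poisson tensor of the slice. Since $|\Pi^l|\asymp|\omega^{d+1-l}|/|\omega^{d+1}|$, we have
$$|\Pi^l|\lesssim|\Pi^l(o)|\quad\text{for all }l.\tag{9}$$
In particular $b_1\Pi$ is bounded. We apply Weinstein's splitting construction [We] to its bracket:

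- Replace $w_2$ by the solution of $\{w_1,w_2'\}_{b_1\Pi}=1$ that vanishes on $\{w_2=0\}$.
- Extend the other coordinates from $\{w_1=w_2=0\}$ so that they commute with $w_1$ and $w_2'$.

Only flows of bounded fields are used, so this change is bounded. It preserves the differentials at $o$, and it preserves the degrees by uniqueness for the transport equations. Now
$$\Pi=b_1^{-1}\partial_{w_1}\wedge\partial_{w_2}+\Pi',$$
where $\Pi'$ involves only the remaining coordinates. Expanding $\Pi^{l+1}$ and using $|\Pi'(o)|\lesssim b_1^{-1}$, we find
$$|\Pi'^{\,l}|\lesssim b_1|\Pi^{l+1}|\lesssim b_1|\Pi^{l+1}(o)|\lesssim|\Pi'^{\,l}(o)|.$$
So $\Pi'$ again satisfies (9), and we can iterate. By homogeneity, the last remaining two-form is $g(z)\,d\tau\wedge dz$, with $g$ bounded and $g(0)=1$. Replacing $\tau$ by $g(z)\tau$ proves the claim.

**Step 2: the Hamiltonian.** In the new coordinates let $W=2z\partial_z-2\tau\partial_\tau$. This field preserves $\omega$ and commutes with $\mathcal E$, so it preserves $\vartheta=\iota_{\mathcal E}\omega$. Moreover,
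$$W+2\mathcal E=w\cdot\partial_w+2z\partial_z .$$
Give $u$ weight one and $z$ weight two, and write $O_l$ for weighted order at least $l$ along the ray through $o$. The coordinate change preserves this order. So the components of $W$ in the original coordinates satisfy
$$W^x=x+O_2,\qquad W^{y'}=y'+O_2,\qquad W^z=2z+O_3.\tag{10}$$

Define $\alpha=\xi\cdot W^x+\eta\cdot W^y$, with coefficients independent of $\xi$. On $\Sigma$ we have $\alpha=\vartheta(W)$, hence $\iota_W\omega=-d\alpha$. Also $\partial_\xi\alpha=W^x$. These two facts show that $H_\alpha=W$ along $\Sigma$.

Put $a_s=s^{-2}\alpha\circ\kappa_s$. Its Hamiltonian field is tangent to $\{p^s=0\}$. By (10), $a_s$ is smooth in $s$, equals $a_0$ at $s=0$, and has property 3.

**Step 3: extension.** We use the linearization argument for Euler-like vector fields [BLM]. The generator of $\kappa_s$ is $H_{a_0}+2\mathcal E$, and $\alpha$ and $p$ are homogeneous of degree one. Hence
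$$s\partial_sa_s=\{a_0,a_s\},\qquad s\partial_sp^s=p^s+\{a_0,p^s\}.$$
With $\gamma_s=(a_s-a_0)/s$, it follows that
$$(\partial_s+H_{\gamma_s})a_s=0,\qquad (\partial_s+H_{\gamma_s})p^s=0\ \text{ on }\{p^s=0\}.$$
Cut off $\gamma_s$ outside a neighborhood of $o$, and let $\Phi_s$ be its Hamiltonian flow, with $\Phi_0=\mathrm{id}$. Near $o$ we then have $a_s\circ\Phi_s=a_0$ and, by Taylor's formula, $p^s\circ\Phi_s=\mathsf g\,p^0$ for a matrix $\mathsf g=1+O(s)$.

Cut off $\mathsf g-1$, and set
$$\tilde p=(\mathsf g\,p^0)\circ\Phi_s^{-1},\qquad a=a_0\circ\Phi_s^{-1},\qquad \mathsf r=(\{\mathsf g,a_0\}\mathsf g^{-1})\circ\Phi_s^{-1}.$$
These functions have the required properties. ∎

## 5. Proof of Theorem 2

Here $Q=m+2k$ with $k\ge1$. Fix a small $\varepsilon>0$. Multiplicative constants may depend on $\varepsilon$, but the constants $C$ in exponents do not. Let $S$ be as in (5), and put
$$\mathcal R=(F_\infty-F_S)(\sqrt L/\lambda).$$
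By (5) and a partition of unity, it suffices to prove
$$\operatorname{Tr}(\psi\mathcal R\psi)=O(\lambda^{Q-1+C\varepsilon})\tag{11}$$
for real $\psi$ supported in a small chart. We may assume that $D$ is spanned there by the fields $\partial_{x_i}+f_i\cdot\partial_y$, with symbols $p_i=\xi_i+f_i\cdot\eta$. We again pass unitarily to Lebesgue measure.

### Step 1: wave packets

We use the parabolic packets of [CF, Sm]. A *packet at $(q,\zeta)$* is a function $\phi$ with
$$\widehat\phi(\theta)=e^{-iq\cdot\theta}|\zeta|^{-(n+1)/4}\,b\big(\theta_\parallel/|\zeta|,\ \theta_\perp/|\zeta|^{1/2}\big).$$
Here $\theta_\parallel$ and $\theta_\perp$ are the components of $\theta$ along and across $\zeta$. The profile $b$ lies in a bounded subset of $C_c^\infty$, and its first argument is within $c_0$ of $1$ on its support. The small constant $c_0$ is fixed in Step 3.

Take one nonzero profile, radial in its second argument. Then $\iint_{|\zeta|\ge1}|\phi\rangle\langle\phi|\,dq\,d\zeta$ is a Fourier multiplier whose symbol is elliptic of order zero. Dividing by its square root at high frequency gives packets $\phi_{q,\zeta}$ for which this integral is $1$ minus a compactly supported multiplier. Consequently
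$$\operatorname{Tr}(\psi\mathcal R\psi)=\iint I(q,\zeta)\,dq\,d\zeta+O(1),\qquad I(q,\zeta)=\langle\mathcal R\psi\phi_{q,\zeta},\psi\phi_{q,\zeta}\rangle=O(1).$$

We now discard several contributions. Points $q$ outside a fixed small neighborhood of $\operatorname{supp}\psi$ contribute $O(1)$. The region $|\zeta|\lesssim\lambda^{1+3\varepsilon}$ has acceptable volume, since $n\le Q-1$. Eigenfunctions with $\lambda_j>2\lambda$ contribute $O(\lambda^{-\infty})$ to $\iint|I|$.

For $\lambda_j\le2\lambda$, the rescaled local subelliptic estimates of Section 3 give
$$\|X_{i_1}\cdots X_{i_l}(\psi\varphi_j)\|\lesssim\lambda^{Q/2+l}.\tag{12}$$
In step two, an ordinary derivative therefore costs at most $\lambda^2$. So the region $|\zeta|\ge\lambda^{2+\varepsilon}$ is negligible.

Suppose next that $\lambda\le|\zeta|\le\lambda^{2+\varepsilon}$ and $|p_i(q,\zeta)|\ge\lambda^{1+\varepsilon}$ for some $i$. Then $p_i(q,\theta)\asymp p_i(q,\zeta)$ on the Fourier support of a packet. Dividing by this frozen symbol and Taylor expanding $f_i$ at $q$, we obtain
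$$\phi=\lambda^{-1-\varepsilon}(\partial_{x_i}+f_i\cdot\partial_y)\phi'+\lambda^{-\varepsilon/2}\phi''+O_{L^2}(\lambda^{-N}),$$
with packets $\phi',\phi''$. Iterating and using (12) shows that $\langle\psi\varphi_j,\phi\rangle=O(\lambda^{-\infty})$.

We are left with $O(\log\lambda)$ regions of the form
$$|p(q,\zeta)|\lesssim\lambda^{1+\varepsilon},\qquad\Omega\le|\eta|<2\Omega,\qquad\lambda^{1+3\varepsilon}\le\Omega\le\lambda^{2+\varepsilon},\tag{13}$$
where $\zeta=(\xi,\eta)$. In these regions $|\zeta|\asymp\Omega$.

### Step 2: the radius attached to a packet

Divide the chart into cubes of side $\lambda^{-\varepsilon}$. On each cube, let $\bar f$ be the Taylor polynomial of $f$ of degree $\lceil3/\varepsilon\rceil$ at the center. Define $\bar p$ and $\bar B$ from $\bar f$.

Let $\rho=\rho(q,\eta)\in[0,\lambda^{-\varepsilon}]$ be the largest radius such that
$$|\bar B^j|\le e^{2n}|\bar B^j(q,\eta/\Omega)|\quad\text{for all }j$$
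on the complex ball of radius $\rho$ about $(q,\eta/\Omega)$. We claim that
$$\operatorname{vol}\{(q,\eta/\Omega):\rho<t\}\lesssim\lambda^\varepsilon t.\tag{14}$$

We may assume $t\le\lambda^{-\varepsilon}$. Let $G$ run over the components of the $\bar B^j$ and all their derivatives. If $t|\partial_lG|\le|G|$ at a point for all $G$ and $l$, then $\rho\ge t$ there by Taylor's formula. On a line parallel to the $l$-th axis, $\partial_lG/G$ is the sum of $(x-x_\nu)^{-1}$ over the complex roots $x_\nu$ of $G$. So the inequality fails on a set of length at most $2(\deg G)^2t$. Fubini's theorem in each cube proves (14).

In Steps 3–5 we prove that, in the region (13),
$$|I(q,\zeta)|\lesssim\min\Big(1,\frac{\lambda^{1+3\varepsilon}}{\Omega\rho}\Big).\tag{15}$$
By (14) and (15), the integral of $|I|$ over that region is at most a constant times
$$\lambda^{m(1+\varepsilon)}\,\Omega^k\,\frac{\lambda^{1+4\varepsilon}}{\Omega}\log\lambda\lesssim\lambda^{m+2k-1+C\varepsilon}.$$
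This gives (11), so only (15) remains.

### Step 3: the model for one packet

We may assume $\rho\ge\lambda^{1+3\varepsilon}/\Omega$. Make a translation, a shear and an orthogonal change of $y$, so that $q=0$, $\bar f(0)=0$ and $\eta=(0,|\eta|)$. Then $|\xi|\lesssim\lambda^{1+\varepsilon}$.

The system $\bar p^{\,\rho}$ has bounded coefficients, and its bracket matrix is $\bar B\circ\kappa_\rho$. By the definition of $\rho$ and homogeneity in $\eta$, it satisfies the hypotheses of Proposition 6 with a uniform $C_0$. Let $U,\tilde p,a$ be given by that proposition, for a small constant $s$. Fix $c_0$ so that the segment $K=\{\tau o:|\tau-1|\le2c_0\}$ lies in $U$.

Set
$$\varrho=s\rho,\quad \hbar=\frac1{|\eta|\varrho^2},\quad\beta=\lambda\varrho\hbar,\quad\Lambda=\frac{\lambda^{1+\varepsilon}}{\Omega^{1/2}},\quad T=\lambda^{1-\varepsilon}\varrho .$$
Our assumptions give
$$1\le\Lambda\lesssim\lambda^{-\varepsilon/2}S,\qquad\Lambda\hbar^{1/2}\lesssim\lambda^{-2\varepsilon},\qquad\hbar/\beta\lesssim\lambda^{-2\varepsilon},\qquad T\hbar/\beta=\lambda^{-\varepsilon}.\tag{16}$$
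Dilate the base unitarily by $(x,y',z)\mapsto(\varrho x,\varrho y',\varrho^2z)$, and quantize with parameter $\hbar$.

On $U$, the operator $(i\lambda)^{-1}(X_i+b_i)_{i\le m}$ then has the same Weyl symbol as
$$P=\beta^{-1}\operatorname{Op}(g\tilde p)+\operatorname{Op}(\mathsf e).$$
Here $g$ is the matrix of the orthonormal frame, cut off so that $g-g(0)=O(\varrho)$ in $C_c^\infty(\mathbb R^{2n})$. The symbol $\mathsf e$ is $O(1/\lambda)$ in $C_c^\infty$. It contains the zeroth-order terms and the Taylor error, which is $O(\beta^{-1}\varrho^{-1}\lambda^{-3})$.

Let $A=\hbar^{-1}\operatorname{Op}(a)$. Up to operators with Schwartz kernels, $A$ generates dilations and the components of $iP$ are divergence-free affine vector fields. So Schwartz space is a core for these operators, and $e^{i\sigma A}$ preserves it.

Properties 1 and 2 and the Weyl calculus give
$$i[P,A]=(1+R_1)P+R_0,$$
where $R_0$ and $R_1$ have Schwartz symbols of size $O(s+\hbar/\beta)$. Commutation with $A$ preserves bounded sets of Schwartz symbols. By induction, $\operatorname{ad}_A^jP=R_{1,j}P+R_{0,j}$ with uniformly bounded operators $R_{1,j},R_{0,j}$.

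It follows that all iterated commutators of $P^*P$ with $A$ are uniformly form-bounded by $1+P^*P$. For $s$ small and $\lambda$ large, we also have
$$i[P^*P,A]\ge P^*P-\tfrac1{10}.$$
Thus Lemma 4 applies to $H=-(1+P^*P)^{-1}$ on the interval corresponding to $1/5<P^*P<5$.

### Step 4: moments of the packet

Let $v$ be $\psi\phi_{q,\zeta}$ in the dilated coordinates. Consider the operators
$$\hbar^{-1/2}\operatorname{Op}(u_j),\qquad(\Lambda\hbar^{1/2})^{-1}\operatorname{Op}(\xi_i),\qquad(\Lambda\hbar)^{-1}z.\tag{17}$$
Before dilation they are, up to bounded factors,
$$\Omega^{1/2}x,\quad\Omega^{1/2}y',\quad\Omega^{-1/2}\partial_{y'},\quad\lambda^{-1-\varepsilon}\partial_x,\quad\Lambda^{-1}\big(\zeta\cdot(x,y)-\xi\cdot x\big).$$
Each of these maps packets to packets. By (16) and the Fourier support of a packet, $v$ is therefore microlocalized in any fixed neighborhood of $K$, modulo $O(\lambda^{-\infty})$ in Schwartz space.

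By property 3, $\Lambda^{-1}A$ is, microlocally on $U$, a polynomial in the operators (17) with coefficients in $\operatorname{Op}S(1)$. Commutation with the operators (17) preserves bounded subsets of $\operatorname{Op}S(1)$. Hence $\|A^jv\|\lesssim\Lambda^j$.

By Lemma 4, the spectral measure $\tilde\nu$ of $\sqrt{P^*P}$ at $v$ has the smooth density required in Lemma 5.

### Step 5: comparison of the wave groups

Let
$$\mathcal D=\begin{pmatrix}0&P^*\\P&0\end{pmatrix},\qquad V(t)=e^{-it\mathcal D}(v,0).$$
The first component of $V(t)$ is $\cos(t\sqrt{P^*P})v$.

Choose cutoffs $\chi_j$ supported in a fixed compact subset of $U$ and equal to $1$ near $K$, with $\chi_{j+1}=1$ near $\operatorname{supp}\chi_j$. Then
$$[\mathcal D,\operatorname{Op}\chi_{j+1}]=O(\hbar/\beta),\qquad[\mathcal D,\operatorname{Op}\chi_{j+1}]\operatorname{Op}\chi_j=O(\lambda^{-\infty}).$$
Duhamel's formula and (16) give
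$$\sup_{|t|\le T}\|(1-\operatorname{Op}\chi_{j+1})V\|\lesssim\lambda^{-\varepsilon}\sup_{|t|\le T}\|(1-\operatorname{Op}\chi_j)V\|+O(\lambda^{-\infty}).$$
By iteration, $V(t)$ stays microlocalized in a compact subset of $U$ for $|t|\le T$.

Cut off $V(t)$ and transplant it to $M$. Up to $O(\lambda^{-\infty})$, it solves the self-adjoint system in which $P$ is replaced by $(i\lambda)^{-1}$ times the horizontal gradient. Let $\nu$ be the spectral measure of $\sqrt L/\lambda$ at $\psi\phi_{q,\zeta}$. By Duhamel's formula, the cosine transforms of $\nu$ and $\tilde\nu$ differ by $O(\lambda^{-\infty})$ for $|t|\le T$.

Lemma 5 and (16) now give
$$|I(q,\zeta)|=|\nu(F_\infty)-\nu(F_S)|\lesssim\frac{\Lambda}{T}+O(\lambda^{-\infty})\lesssim\frac{\lambda^{2\varepsilon}}{\Omega^{1/2}\rho}\le\frac{\lambda^{1+3\varepsilon}}{\Omega\rho}.$$
This proves (15), and with it Theorem 2. ∎

## 6. Proof of Theorem 3

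For a real one-form $a$ on $\mathbb R^2$, put
$$H_\tau(y,\eta)=|\eta-\tau a(y)|^2+\tau,\qquad\mathcal P_\tau=(-ih\nabla-\tau a)^2+\tau=\operatorname{Op}_h(H_\tau).$$
The next proposition produces almost $h^{-1}$ quasimodes at a single energy, for a whole range of $\tau$.

**Proposition 7.** *Let $0<\gamma<1/8$. There are a disc $\mathbb D$, a smooth one-form $a$ compactly supported in $\mathbb D$, and a sequence $h\to0$ with the following property. Whenever $|\tau-3/4|\le h^\gamma$, there is a subspace of $C_c^\infty(\mathbb D)$ of dimension $\gtrsim h^{-1+4\gamma}$ on which*
$$\|(\mathcal P_\tau-1)u\|\lesssim h^{5/4}\|u\|.$$

We prove it in §§6.1–6.2. The construction is modeled on achromatic beam lines in accelerator optics.

### 6.1. A return map equal to the identity to high order

Take an embedded plane curve with arclength $s$ and curvature $\kappa(s)$. In tubular coordinates the Euclidean metric is $(1+\kappa x)^2ds^2+dx^2$. Near the curve set
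$$a=\big(1-\tfrac23\kappa(s)x+v_2(s)x^2+v_3(s)x^3\big)\,ds .$$
We regard $(\kappa,v_2,v_3)$ as a control.

Put $\delta=\tau-3/4$, and let $\xi$ be dual to $x$. Solve $H_\tau=1$ for the momentum dual to $s$. With $s$ as time, the forward trajectories are then governed by the Hamiltonian
$$K_s=-\tfrac54+K^0+\kappa K^1-v_2\tau x^2-v_3\tau x^3,$$
where
$$K^0=\tfrac12-\delta-\sqrt{\tfrac14-\delta-\xi^2},\qquad K^1=x\Big(\tfrac23\tau-\sqrt{\tfrac14-\delta-\xi^2}\Big).$$

Let $\mathfrak m$ be the maximal ideal of $\mathbb R[[x,\xi,\delta]]$, and fix an integer $N\ge4/\gamma$. Then $K_s+5/4$ defines an element of $\mathfrak g=\mathfrak m^2/\mathfrak m^{N+1}$, a Lie algebra under the Poisson bracket in $(x,\xi)$.

Give $x,\xi$ weight one and $\delta$ weight two. Then $\mathfrak g=\mathfrak{sl}_2\ltimes\mathfrak n$, where the nilpotent ideal $\mathfrak n$ consists of the terms of weight at least three. Let $\mathcal N=\exp\mathfrak n$ and $G=SL_2(\mathbb R)\ltimes\mathcal N$.

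By time-ordered exponentiation, each control defines an element of $G$, and concatenation corresponds to multiplication. This element determines the $(N-1)$-jet of the flow, including the displacement $\int\partial_\delta K_s\,ds$ of the variable conjugate to $\delta$.

Call a smooth control a *cell* if it vanishes near the ends of its interval and its curve is the graph of a function of modulus less than $1$ that vanishes near its ends. The elements defined by cells form a semigroup $\mathcal S\subset G$.

**Lemma 8.** *$\mathcal S=G$.*

*Proof.* **(a) Generation.** The weight-three part of $\mathfrak n$ is spanned by $\delta x$, $\delta\xi$ and the cubics in $(x,\xi)$. Brackets of cubics generate all homogeneous polynomials in $(x,\xi)$ of degree at least three. Brackets with $\delta x$ and $\delta\xi$ generate the remaining monomials, including $\delta^2=\{\delta\xi,\delta x\}$.

Thus $[\mathfrak n,\mathfrak n]$ consists of the terms of weight at least four. It follows that $\mathfrak g$ is perfect, and that $-I\in SL_2$ acts as $-1$ on $\mathfrak n/[\mathfrak n,\mathfrak n]$.

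Modulo $[\mathfrak n,\mathfrak n]$, the elements $K^0$, $K^1$, $\tau x^2$, $\tau x^3$ are
$$\xi^2,\qquad\tfrac53\delta x+x\xi^2,\qquad\tfrac34x^2,\qquad\tfrac34x^3 .$$
These generate $\mathfrak g/[\mathfrak n,\mathfrak n]$. Since $\mathfrak n$ is nilpotent, the four elements generate $\mathfrak g$.

**(b) $\mathcal S$ has nonempty interior.** Adjoin the moving frame of the curve, to get a control system on $G\times SE(2)$. Its Lie algebra projects onto both factors. One factor is perfect and the other is solvable, so this Lie algebra is the full product.

Krener's accessibility theorem [Kr] then provides piecewise constant controls, bounded by $1$ and of arbitrarily short total duration, whose endpoint is somewhere a submersive function of the durations. Smooth these controls and make them vanish near the ends. This changes the endpoint map uniformly little, so its image still has interior by degree theory.

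Hence an open subset of $G$ is realized by short, nearly straight curves with one common final frame. Appending a fixed piece that returns to the axis turns them into cells. So the interior $\mathcal U$ of $\mathcal S$ is nonempty, and $\mathcal S\mathcal U\subset\mathcal U$.

**(c) $\mathcal U$ meets $[\mathcal N,\mathcal N]$.** The $SL_2$ component is the flow of $\dot x=2\xi$, $\dot\xi=\frac32v_2x$. Using the zero control and short pulses of $v_2$, we see that the closure of the image of $\mathcal S$ in $SL_2$ contains
$$\begin{pmatrix}1&1\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\c&1\end{pmatrix}\quad(c\in\mathbb R).$$
It therefore contains a quarter turn, hence all upper unipotent matrices, hence all of $SL_2$.

Since $\mathcal U$ is open and $\mathcal S\mathcal U\subset\mathcal U$, some $g\in\mathcal U$ projects to $-I$. By (a), $g^2\in\mathcal U\cap[\mathcal N,\mathcal N]$.

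**(d) Conclusion.** An open subsemigroup $\mathcal V$ of a simply connected nilpotent group that meets the commutator subgroup is the whole group (cf. [HHL]). We recall the proof, which is by induction on the step. It suffices to show that $\mathcal V$ contains the identity, and this is immediate in the abelian case.

Otherwise let $Z$ be the last nontrivial term of the lower central series. By induction, $\mathcal V$ maps onto the quotient by $Z$. Take any $X$ in the Lie algebra, and $Y$ in the next-to-last term. Then $\mathcal V$ contains $e^{\pm X}$ and $e^{\pm Y}$ up to factors in $Z$. Multiplying their $j$-th powers gives
$$\exp(j^2[X,Y]+O(j))\in\mathcal V\cap Z .$$
So the open semigroup $\mathcal V\cap Z$ of the vector group $Z$ lies in no half-space. Some positive integer combination of its rational points is therefore zero, as required.

Applying this to $\mathcal U\cap\mathcal N$ shows that $1\in\mathcal U$. Since $G$ is connected, $\mathcal S=G$. ∎

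Now take a smooth symmetric convex U-turn, straight near its ends and of width greater than $2$. By Lemma 8, we can follow it by a cell whose element of $G$ is the inverse of that of the U-turn. Repeating this pair once gives an embedded closed curve, of some length $\ell$, whose element of $G$ is the identity. Cut off $a$ outside a tubular neighborhood of this curve.

For $\tau=3/4$, the curve lifts to a periodic orbit $x=\xi=0$ in $\{H_\tau=1\}$. Its action $\oint\eta\,dy$ is $\mathcal A_0=5\ell/4$. Write $O_N$ for terms that vanish to order $N$ at this orbit, jointly in phase space and in $\delta$.

On $\{H_\tau=1\}$, the return map to $\{s=0\}$ is $(x',\xi')=(x,\xi)+O_N$. The action $\mathcal A$ over one turn satisfies
$$d\mathcal A=\xi'dx'-\xi\,dx-\Big(\int\partial_\delta K_s\,ds\Big)d\delta=O_N,$$
so $\mathcal A=\mathcal A_0+O_{N+1}$.

Nearby energies follow by scaling. Define $\tau'=\tau'(E,\tau)$ by
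$$\sqrt{1-\tau'}/\tau'=\sqrt{E-\tau}/\tau .$$
Multiplying $\eta$ by $\tau/\tau'$ maps $\{H_{\tau'}=1\}$ onto $\{H_\tau=E\}$. So at energy $E$ the return map is again the identity up to $O_N$, and the action is
$$\mathcal A_0+f_\tau(E)+O_{N+1},\qquad f_\tau(E)=\mathcal A_0(\tau/\tau'-1).$$
Here $f_\tau(1)=0$ and $f_\tau'>0$. Differentiating the action in $E$ shows that the return time is $f_\tau'(E)+O_N$. Consequently, *the time-one flow of $f_\tau(H_\tau)$ is the identity up to $O_N$.*

### 6.2. Quasimodes

Extend $f_\tau$ to a smooth nondecreasing function that vanishes only at $1$ and is locally constant outside a neighborhood of $1$. Then
$$\mathcal F:=f_\tau(\mathcal P_\tau)=\operatorname{Op}_h(f_\tau(H_\tau))+O(h^2).$$
For $\zeta=(y_0,\eta_0)$, let
$$g_\zeta(y)=(\pi h)^{-1/2}e^{i\eta_0\cdot(y-y_0)/h-|y-y_0|^2/2h}.$$

We use the propagation theorem for coherent states [CR]. For bounded times, and up to $O(h^{1/2})$ in $L^2$, the center of $g_\zeta$ follows the Hamiltonian flow. Its shape follows the metaplectic lift of the linearized flow, and its phase is the classical action divided by $h$.

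Let $|\delta|\le h^\gamma$, and take $\zeta$ in the section
$$\{s=0,\ H_\tau=1,\ |x|,|\xi|\le h^\gamma\}$$
near our orbit. Since $N\gamma\ge4$, §6.1 gives
$$e^{-i\mathcal F/h}g_\zeta=\pm e^{i\mathcal A_0/h}g_\zeta+O(h^{1/2}).$$
The sign is independent of $\zeta$, $\tau$ and $h$, by continuity. Restrict $h$ to the sequence for which $\pm e^{i\mathcal A_0/h}=1$. Then
$$u_\zeta=\int_0^1e^{-it\mathcal F/h}g_\zeta\,dt\quad\text{satisfies}\quad\mathcal Fu_\zeta=ih(e^{-i\mathcal F/h}-1)g_\zeta=O(h^{3/2}).$$
Since $u_\zeta$ is localized near energy $1$, we also have $(\mathcal P_\tau-1)u_\zeta=O(h^{3/2})$.

Next,
$$\|u_\zeta\|^2=\int_{-1}^1(1-|t|)\langle e^{-it\mathcal F/h}g_\zeta,g_\zeta\rangle\,dt .$$
By Egorov's theorem at scale $h^{1/2-\gamma}$, the integrand is $O(h^\infty)$ unless $t$ is within $h^{1/2-\gamma}$ of $0$ or $\pm1$. The neighborhoods of $\pm1$ contribute $O(h^{1-2\gamma})$. Near $0$, replacing the symbol by its linear part at $\zeta$ gives
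$$\langle e^{-it\mathcal F/h}g_\zeta,g_\zeta\rangle=e^{-t^2|\nabla f_\tau(H_\tau)(\zeta)|^2/4h}+O(h^{1/2-3\gamma}).$$
Since $\gamma<1/8$, we conclude that $\|u_\zeta\|^2\asymp h^{1/2}$. So the relative error of the quasimode $u_\zeta$ is $O(h^{5/4})$.

Choose $\asymp h^{-1+4\gamma}$ points $\zeta$ in the section, separated by $h^{1/2-\gamma}$. The flow is transverse to the section and returns to within $O(h^4)$ of its starting point. So for $|t|\le1$, the trajectory of one point stays at distance $\gtrsim h^{1/2-\gamma}$ from the other points.

By Egorov's theorem, the $u_\zeta$ are pairwise orthogonal up to $O(h^\infty)$, and so are the $(\mathcal P_\tau-1)u_\zeta$. Cutting them off inside a large disc $\mathbb D$ costs $O(h^\infty)$. Their span proves Proposition 7. ∎

### 6.3. The five-manifold

Let $M_0$ be the Heisenberg nilmanifold, the quotient of $\mathbb R^3$ by
$$(u_1,u_2,z)\mapsto(u_1+j_1,\ u_2+j_2,\ z+j_1u_2+j_3),\qquad j\in\mathbb Z^3.$$
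Let $\mathsf A$ be a smooth one-form on $\mathbb T^2$. On $M=M_0\times\mathbb T^2$, with Lebesgue measure, take the orthonormal frame
$$X_1=\partial_{u_1},\qquad X_2=\partial_{u_2}+u_1\partial_z,\qquad X_{2+j}=\partial_{x_j}-\mathsf A_j(x)\partial_z\quad(j=1,2).$$
Since $[X_1,X_2]=\partial_z$, this structure has rank four and step two for every $\mathsf A$.

On the Fourier mode $\partial_z=2\pi il$ with $l\ge1$, the operator $-X_1^2-X_2^2$ on $M_0$ has the lowest Landau level $2\pi l$, with multiplicity $l$. Thus $L$ contains $l$ copies of the operator
$$2\pi l+(-i\nabla-2\pi l\,\mathsf A)^2\quad\text{on }\mathbb T^2.\tag{18}$$

Choose disjoint open discs $O_J\subset\mathbb T^2$ for $J\ge5$. For each $J$, take $a$ and $\mathbb D$ from Proposition 7 with $\gamma=1/(10J)$. Choose $h$ in the corresponding sequence, and define $\lambda=\lambda_{(J)}$ and $\rho$ by
$$h=\lambda^{-1+1/J},\qquad\rho=\lambda^{-1/J}.$$
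Pack $\asymp_J\rho^{-2}$ disjoint discs $x_\nu+\rho\mathbb D$ into $O_J$. On each of them set
$$\mathsf A_j(x)=\lambda^{-1}a_j\big((x-x_\nu)/\rho\big),$$
and set $\mathsf A=0$ elsewhere. The part of $\mathsf A$ in $O_J$ has $C^{J-1}$ norm $O_J(\lambda^{-1/J})$. We take $\lambda_{(J)}$ so large that this norm is at most $2^{-J}$. Then $\mathsf A$ is smooth.

Put $\tau=2\pi l/\lambda^2$. On each small disc, (18) is exactly $\lambda^2\mathcal P_\tau$ in the variable $(x-x_\nu)/\rho$. There are $\asymp\lambda^2h^\gamma$ values of $l$ with $|\tau-3/4|\le h^\gamma$, and each occurs with multiplicity $\asymp\lambda^2$. Moreover $h^{5/4}\le1/\lambda$, since $J\ge5$.

Proposition 7 therefore gives a space on which $\|(L-\lambda^2)u\|\le C_J\lambda\|u\|$, of dimension at least a constant $c_J>0$ times
$$\lambda^4h^\gamma\cdot\rho^{-2}\cdot h^{-1+4\gamma}=\lambda^{5+1/J}h^{5\gamma}\ge\lambda^{5+1/(2J)} .$$
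By the spectral theorem, at least this many frequencies $\lambda_j$ lie within $C_J$ of $\lambda$. Some interval of length one thus contains at least $c_J'\lambda^{5+1/(2J)}$ of them.

The constants $C_J$ and $c_J'$ do not depend on the choice of $\lambda_{(J)}$ or on the other discs. We may therefore choose $\lambda_{(J)}$ so large that also $\lambda\ge J+2C_J$ and $c_J'\lambda^{1/(2J)}\ge J\,\Psi(2\lambda)$. Letting $J\to\infty$ proves Theorem 3. ∎
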